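# Decremental Connectivity in Sparse Graphs Requires Superlinear Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that connectivity under edge deletions cannot be maintained in linear total time in general graphs. In the cell-probe model with $\Theta(\log n)$-bit words, $O(n)$ deletions and $Q\ge n$ connectivity queries on an $n$-vertex graph of maximum degree 3 require $\Omega(Q\,\alpha(Q,n))$ time, where $\alpha$ is the inverse Ackermann function. The bound is unconditional and allows amortization and Monte Carlo randomization. If queries take constant time, then preprocessing and deletions must write $\omega(n)$ cells.

Linear total time is known for forests, for planar graphs, and for graphs with $\Omega(n\operatorname{polylog} n)$ edges [Aamand et al., ICALP'23]. Our result shows that the last of these theorems is false without a density assumption. To our knowledge, it is the first superlinear cell-probe lower bound for the problem.

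## 1 Introduction

In decremental connectivity, we are given an undirected graph with $n$ vertices and $m$ edges. Edges are deleted online, and in between we are asked whether two given vertices are connected. Aamand, Karczmarz, Łącki, Parotsidis, Rasmussen, and Thorup [AKL+23] handle all deletions in $O(m+n\log^7 n)$ time with constant query time. This is optimal except on sparse graphs, and it raises the question of whether $O(m+n)$ time is possible on every graph.

We show that it is not. Deletions are subject to the same inverse-Ackermann lower bound as insertions, even in graphs of maximum degree 3.

### 1.1 Connectivity

**Linear-time algorithms.** Linear total time with constant query time was obtained for forests by Alstrup, Secher, and Spork [ASS97], for planar graphs by Łącki and Sankowski [ŁS17], and for minor-free graphs by Holm and Rotenberg [HR21]. Thorup [Tho99] achieved it for $m=\Omega(n^2)$, and [AKL+23] for $m=\Omega(n\log^7 n)$. For arbitrary sparse graphs, one can use the fully dynamic structure of Huang et al. [HHK+23], at an expected amortized cost of $O(\log n(\log\log n)^2)$.

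The problem is also linear when the order of deletions is known in advance. One computes a maximum spanning forest with respect to deletion times [FW94] and applies [ASS97] to it. A lower bound must therefore exploit that deletions arrive online.

**Connectivity lower bounds.** Incremental connectivity has amortized complexity $\Theta(\alpha)$. The upper bound is due to Tarjan [Tar75]. The cell-probe lower bound for union-find is due to Fredman and Saks [FS89], and was refined in [ABR99] and extended to Boolean queries in [KST02]. Fully dynamic connectivity needs $\Omega(\log n)$ time per operation [PD06].

For deletions only, there is a worst-case bound of $\Omega(\log n/\log\log n)$ [AHR98] and an inverse-Ackermann bound for pointer machines [LaP96]. Both already hold for forests, where the word RAM achieves constant amortized time. Recent amortized lower bounds concern other problems, such as decremental subtree sums [BS26], and directed reachability and subgraph connectivity [Ko26].

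### 1.2 Results

All results are in the cell-probe model with $\Theta(\log n)$-bit words, so they apply to the word RAM. Each answer may be wrong with probability $1/3$, and the adversary is oblivious.

**Theorem 1.1.** *Let $Q\ge n$. For every decremental connectivity data structure, there is an $n$-vertex graph of maximum degree 3 and a sequence of $O(n)$ deletions and at most $Q$ queries whose expected cost, including preprocessing, is $\Omega(Q\,\alpha(Q,n))$.*

We also obtain a trade-off. Let $\lambda_k$ be the inverse of the $k$th row of Ackermann's function. It is unbounded for every fixed $k$.

**Theorem 1.2.** *Suppose every query makes at most $q$ probes in expectation. Then on some $n$-vertex graph of maximum degree 3 and some deletion sequence, preprocessing and deletions write $\Omega(n\,\lambda_{O(q)}(n))$ cells in expectation. This holds even if their reads are free.*

**Corollary 1.3.** *Suppose a data structure with constant query time achieves $O(m)$ total update time on all graphs with $n$ vertices and $m=m(n)\ge n$ edges. Then $m=\Omega(n\lambda_k(n))$ for some constant $k$. In particular, $m=O(n\alpha(n))$ is impossible.*

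**Corollary 1.4.** *For every fixed $k$, Theorems 1.1 and 1.2 hold for decremental $k$-edge-connected components and classes in multigraphs of maximum degree $3k$.*

We do not prove a matching upper bound for general graphs.

### 1.3 Techniques

#### 1.3.1 Unions from deletions

If a vertex has several possible parents and we delete the edges to all but one, we have in effect performed a union. Our graph is a tree of *blocks*. When a block is *born*, it is cut off from its parent, and deletions route the *terminals* attached to it into its children. Each terminal passes through $\log^*n$ nested blocks.

The outer induction follows Fredman and Saks [FS89]. If there are few writes per terminal, then there is a long range of depths during which the first cell read by a query is rarely rewritten. We eliminate this probe and recurse within that range. Two obstacles are specific to deletions.

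#### 1.3.2 Buffers

A random union carries $\Theta(\log n)$ bits, whereas the fate of an edge carries one bit. A data structure could therefore pack the recent changes of many terminals into a small table, paying $o(1)$ writes per terminal.

To prevent this, we let sibling blocks live at many different speeds. A cell can be a useful buffer for only one speed, and a query does not know its own speed. This idea comes from lower bounds for external-memory dictionaries [YZ10, VZ13, IP12]. Cells shared by very many queries are given away for free, as with the published bits of [PT06].

#### 1.3.3 Queries with two vertices

If the query algorithm knew the graph, it could often identify the block containing both its vertices by intersecting the sets of blocks they can reach. We therefore place a random layered network inside each block, in the spirit of the butterfly instances of [Păt11].

We use cell sampling [PTW10, Lar12] to show that a few probes cannot see through this network. It follows that every rarely shared cell serves only a few terminals, which is what the outer induction needs.

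## 2 Preliminaries

Logarithms are binary.

**The model.** Memory consists of $w$-bit cells with $w$-bit addresses, where $\log n\le w=O(\log n)$. Its initial contents do not depend on the input. The graph is then written into $O(m+n)$ cells, and we count these writes as part of preprocessing. Only the memory is retained between operations. An operation costs the number of cells it reads or writes, and at least one. Computation and random bits, called *coins*, are free. On every fixed graph and operation sequence, each answer must be correct with probability at least $2/3$.

**Ackermann's function.** For integers $x\ge2$, let $A_1(x)=2^x$, and let $A_{k+1}(x)$ be the result of applying $A_k$ to $x$ exactly $x$ times. Define
$$\lambda_k(n)=\min\{x\ge 2:A_k(x)\ge n\},\qquad \alpha(Q,n)=\min\{k:A_k(\lceil Q/n\rceil+1)\ge n\},$$
and $\alpha(n)=\alpha(n,n)$. The usual definitions of $\alpha$ differ from this one by $O(1)$. We use that $A_k(A_k(x))\le A_{k+1}(x)$ and that $n\le A_2(\log^*n)$.

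**Information.** We use the chain rule and Pinsker's inequality. The latter implies that the joint law of $(V,W)$ is within total variation distance $\sqrt{I(V;W)}$ of the product of its marginals.

## 3 A Useful Property of Random Networks

An *$(N,B,D)$-network* has layers $V_0,\dots,V_D$ of $N$ vertices each. Its $\ell$th *stage* consists of $B$ independent, uniformly random perfect matchings between $V_{\ell-1}$ and $V_\ell$.

A *setting* $b\in[B]^D$ selects one matching in each stage. The *route* $(y,b)$ is the path from $y\in V_0$ to $V_D$ along the selected matchings. Routes with the same setting and different starting vertices are vertex-disjoint.

The proofs of Lemmas 3.1, 4.1, and 5.3 are in Section 8.

**Lemma 3.1.** *Let $\gamma\le2^{-8}$ be a power of two and let $B=16\gamma^{-4}$. With probability $1-O(D/N)$, an $(N,B,D)$-network is* expanding*, meaning that every edge set with at most $16N$ edges in each stage contains at most a $\gamma^{D/3}$ fraction of all routes.*

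## 4 The Hard Instance

Until Section 7, $n$ is a large power of two and denotes the number of terminals. Let $L=\log^*n$. For depths $i\le L$, set
$$\gamma_i=2^{-i^3},\qquad B_i=16\gamma_i^{-4},\qquad H_i=4^iB_i,\qquad E_i=2^i,$$
$$M_1=n,\qquad \log M_{i+1}=\lfloor 2^{-i-5}\log M_i\rfloor,\qquad N_i=M_i/H_i.$$
For $i<L$ and $e\in[E_i]$, set
$$d_i=M_i/M_{i+1},\qquad X_i=M_{i+1}^8,\qquad K_{i,e}=X_i^{2e},\qquad T_i=\prod_{\ell=i}^{L-1}K_{\ell,E_\ell},$$
and let $T_L=1$. All these numbers are powers of two, and $\log M_{i+1}=\lfloor2^{-i(i+11)/2}\log n\rfloor$. Hence:

1. $M_L\ge2^{\sqrt{\log n}}$, whereas $2^{O(L^4)}\le\log n$. So any fixed polynomial in $w$, $B_i^i$, $H_i$, and $E_i$ is smaller than $M_L$.
2. $d_i\ge X_i^{2E_i+2}$ and $T_i\le M_i$.
3. $w/\log M_{i+1}=O(2^{i^2})$.

**The graph.** The blocks form a rooted tree. The root has depth 1, and each block of depth $i<L$ has $d_i$ children. Every block of depth $i$ has $N_i$ vertices called *ports*, and a *hub* adjacent to all of them. A block of depth $i<L$ also has the following.

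- It has its own independent $(N_i,B_i,i)$-network, whose first layer is its set of ports.
- The last layer is divided into $d_i$ equal *groups*, one for each child. Each vertex of a group is joined to one port of that child, and each such port receives $H_{i+1}/H_i$ edges.
- It has two *poles*, both adjacent to the hub of every child.

Finally, there are $n$ *terminals* of degree one, with $H_1$ of them attached to each port of the root.

Depth $i$ contributes $O(iB_in/H_i)=O(in/4^i)$ vertices and edges, so the graph has size $O(n)$. To make it simple and of maximum degree 3, replace each nonterminal vertex by a path that is never deleted, with one vertex per incident edge. This does not affect connectivity between terminals, and we ignore it from now on.

**The deletions.** Time is integral. Every block $\tau$ has a *lifetime* $I(\tau)$, which is an interval of times. The root has lifetime $[0,T_1)$.

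Let $\tau$ have depth $i<L$. For each $e\in[E_i]$, divide $I(\tau)$ into $K_{i,e}$ equal *slots of type $e$*. The block makes three independent, uniformly random *choices*:

- a setting of its network;
- a *color* for each child, which is one of the two poles;
- an assignment of its children to slots, such that each slot of type $e$ receives $d_i/(E_iK_{i,e})$ children.

The lifetime of a child is its slot.

A block $\tau$ is *born* at the first time $s(\tau)$ of its lifetime, with parents first in case of ties. At its birth we delete all remaining edges at its hub and all matchings not selected by its setting. For each child, we also delete the edge from the child's hub to the pole that is not its color.

Following the selected routes takes each terminal $x$ through one port of one block $\tau_i(x)$ at every depth $i$. We call $x$ a terminal *of* that port and of that block. At depth $i$, every port has exactly $H_i$ terminals, and every block has exactly $M_i$.

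**Lemma 4.1.** *Let $x,x'$ be terminals of a block that has been born, and suppose that the children containing them have not been born. Then $x$ and $x'$ are connected if and only if these children have the same color.*

**Batches and frames.** A depth-$i$ *batch* is the set of depth-$i$ blocks reached from the root through a given sequence of slots. We identify a batch with this sequence. Its members are random, but its size and its lifetime are not. Every time lies in the lifetimes of exactly $E_1\cdots E_{i-1}$ depth-$i$ batches.

By induction, the lifetime of a depth-$i$ batch has length $gT_i$ for an integer $g$. It splits into $g$ residue classes modulo $g$. We call them *grids*, and each has $T_i$ points. A *frame* is a pair $(\mathcal B,\Gamma)$ of a batch and one of its grids.

The spacing of a child batch is $gK_{i,E_i}/K_{i,e}$, a multiple of $g$. Thus each frame of depth $i+1$ lies in a unique frame of depth $i$.

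**Tests.** For $j<L$, a *depth-$j$ test* is generated by picking a uniform depth-$j$ block $\tau_j$, two independent uniform terminals $x,x'$ of it, and a uniform time $t\in I(\tau_j)$. The test is *open* if neither $\tau_{j+1}(x)$ nor $\tau_{j+1}(x')$ is born by time $t$.

For each $i\le j$, the test has a depth-$i$ frame, namely the batch of $\tau_i=\tau_i(x)$ together with the grid containing $t$. Given the instance, $x$ is uniform among all terminals, and this grid is uniform among the grids of the batch. The same holds for $x'$.

## 5 Eliminating Probes

**Definition 5.1.** A *$(C,q)$-scheme* consists of a writer and a reader.

- The *writer* writes cells at times $-1,0,1,\dots$, making at most $Cn$ writes in expectation. Its writes at time $t$ are an arbitrary function of the graph, the coins, and the history of deletions up to time $t$.
- The *reader* is given two terminals and the coins. It adaptively reads exactly $q$ cells and outputs a bit. For every fixed instance, pair of terminals, and time $t$, its output on the memory at the end of time $t$ tells whether the terminals are connected, with probability at least $49/50$.

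**Theorem 5.2.** *If a $(C,q)$-scheme exists for integers $C\ge2$ and $q\ge1$, then $n\le A_{2q+O(1)}(C)$.*

Fix a scheme. The *run* consists of the graph, the choices of all blocks, and the coins. Put
$$\delta=\frac1{100q},\qquad a_0=\lceil c_0(q+\log C)\rceil,$$
where $c_0\ge40$ is a sufficiently large constant.

We only work at depths $a$ with $a_0\le a<L$, so we may assume $q\le L$. Every $o(1)$ term below is $O(1/\sqrt{\log n})$ and is therefore negligible compared with $\delta$.

### 5.1 Publishing cells

A *depth-$a$ publication* assigns to every depth-$a$ frame $(\mathcal B,\Gamma)$ a set $P$ of at most $|\mathcal B|/(T_aw^2)$ addresses. The set may depend on the entire run. A deeper frame can *inherit* the set of the depth-$a$ frame containing it. This again gives a publication, because batch sizes increase with depth and $T_i$ decreases.

A test of depth at least $a$ is *$k$-stale for $P$* if each of the first $k$ addresses read by the reader either lies in the set $P$ of the test's frame, or is not written during $[s(\tau_a),t]$.

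The *advice* $\Phi$ of a frame lists the addresses in $P$ and their contents at all times in $\Gamma$. It can be encoded in $3|\mathcal B|/w$ bits. The *snapshot* of a batch is the memory just before its lifetime begins.

For terminals $x,x'$ of a block in $\mathcal B$ and a time $t\in\Gamma$, the *simulation* runs the reader on $x,x'$. It answers reads in $P$ from the advice for time $t$, and all other reads from the snapshot. On a $k$-stale test with $k<q$, the simulation and the reader have the same first $k+1$ addresses. On a $q$-stale test they have the same output.

The advice may depend on what happens inside the batch, but it says little about a typical member. To make this precise, let $Z_\tau$ denote the choices of $\tau$ and all its descendants. Let $F$ consist of the graph, the coins, and the choices of all blocks other than the members of $\mathcal B$ and their descendants.

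Then $F$ determines the members of $\mathcal B$, the terminals of their ports, and the snapshot. Given $F$, the variables $Z_\tau$ for $\tau\in\mathcal B$ are independent. Order the members of $\mathcal B$, and let $Z_{<\tau}$ list the variables of the members preceding $\tau$.

A test of depth $j\ge a$ can be generated in three steps.

1. Draw the run.
2. Pick a uniform depth-$a$ block $\tau$ and a uniform grid $\Gamma$ of its batch $\mathcal B$.
3. Pick a uniform depth-$j$ descendant $\tau_j$ of $\tau$, two independent uniform terminals of $\tau_j$, and a uniform time in $\Gamma\cap I(\tau_j)$.

In the *ideal experiment*, step 3 uses a fresh independent copy of $Z_\tau$. The snapshot and the advice still come from the real run.

**Lemma 5.3.** *Consider an event determined by the frame, $F$, $\Phi$, $\tau$, $Z_{<\tau}$, the version of $Z_\tau$ used in step 3, and the test. Its probabilities in the real and ideal experiments differ by $o(1)$.*

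### 5.2 Unpublished cells have few owners

Fix $k<q$, a depth $a$ with $a_0\le a\le L-2$, and a depth-$a$ publication $P$. Let $f_t(x,x')$ be the $(k+1)$st address read by the simulation.

**Lemma 5.4.** *There is a depth-$(a+1)$ publication $P'$, containing the sets inherited from $P$, with the following property. Fix any distribution of $j$ on $\{a+1,\dots,L-1\}$. For every run, depth-$(a+1)$ frame, and address $c$, one can choose a set $\operatorname{Own}(c)$ of at most $32H_a/\delta^2$ terminals so that, with probability at least $1-2\delta$, the address $c=f_t(x,x')$ of a depth-$j$ test satisfies*
$$c\in P'\quad\text{or}\quad x\in\operatorname{Own}(c)\quad\text{or}\quad x'\in\operatorname{Own}(c).$$

The rest of this subsection proves the lemma, apart from one step that is deferred to Section 6. Here and in Section 6 we drop the subscript $a$, and write $M'=M_{a+1}$ and $T'=T_{a+1}$. Recall that $X=M'^8$ and $T'\le M'$.

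**The new publication.** Fix a frame $(\mathcal B,\Gamma)$ and a time $t\in\Gamma$. An address $c$ is *crowded at $t$* if some block of $\mathcal B$ has more than $M^2/X$ ordered pairs of terminals with $f_t(x,x')=c$. At most $X|\mathcal B|$ addresses are crowded at $t$.

Let $\sigma$ be a child of a block $\tau\in\mathcal B$. Let $D_t(\sigma)$ be the set of addresses $f_t(x,x')$, over all pairs that *some* setting of $\tau$ routes together into $\sigma$. Then $|D_t(\sigma)|\le B^aM'^2\le M'^3$.

Let $\mu_t(c)$ be the number of children $\sigma$, over all blocks of $\mathcal B$, with $c\in D_t(\sigma)$. At time $t$, the address $c$ is

- *$e$-heavy* if $\mu_t(c)\ge K_eX$;
- *$e$-light* if $\mu_t(c)\le K_e/X$;
- *$e$-medium* otherwise.

Since $K_e=X^{2e}$, an address is $e$-medium at $t$ for at most one $e$. All these notions are determined by $F$ and $\Phi$.

Consider a depth-$(a+1)$ frame $(\mathcal B',\Gamma')$ inside $(\mathcal B,\Gamma)$ whose last slot has type $e$. Let $P'$ consist of $P$ and all addresses that are crowded or $e$-heavy at some time in $\Gamma'$.

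We have $|\mathcal B'|=d|\mathcal B|/(EK_e)\ge X^2|\mathcal B|/E$. So the number of new addresses is at most
$$T'\left(X|\mathcal B|+\frac{d|\mathcal B|M'^3}{K_eX}\right)\le\frac{2ET'M'^3}{X}|\mathcal B'|\le\frac{|\mathcal B'|}{2T'w^2}.$$
The last expression also bounds $|P|$, so $P'$ is a publication.

For a test, write $c=f_t(x,x')$ and $\sigma=\tau_{a+1}$, and let $e$ be the type of the slot of $\sigma$. We bound the probabilities of three events in the ideal experiment.

**Event 1: $c$ is $e$-medium at $t$.** Condition on the run, $\tau$, and $\Gamma$. The terminals $x,x'$ depend on settings but not on slots. Given $e$, the successive slots are uniform, and all slots of one type in a lifetime contain equally many points of $\Gamma$. Hence $t$ is uniform on $\Gamma$.

Thus $e$ is uniform and independent of $(x,x',t)$. The event has probability at most $1/E=2^{-a}$.

**Event 2: a collision between children.** Say that a child of a block in $\mathcal B$ *claims* an address for the frame $(\mathcal B',\Gamma')$ if, at some time $u\in\Gamma'$, the address is $e$-light and lies in that child's set $D_u$. This does not depend on which slot the child receives. A child claims at most $T'M'^3$ addresses, and an address is claimed by at most $T'K_e/X$ children.

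Event 2 says that $\sigma$ claims $c$, and that so does another child placed in the same slot, whose parent is $\tau$ or precedes $\tau$.

A given sibling of $\sigma$ shares its slot with conditional probability at most $1/(EK_e)$. Siblings therefore contribute at most $T'/X=o(1)$.

For earlier parents, consider the members of $\mathcal B'$ in the real run. Together they claim at most $|\mathcal B'|T'M'^3$ addresses. The fraction of the $d|\mathcal B|$ children that claim one of these addresses is at most
$$\frac{|\mathcal B'|T'M'^3\cdot T'K_e/X}{d|\mathcal B|}=\frac{T'^2M'^3}{EX}=o(1).$$
In the ideal experiment, $\sigma$ is uniform among these children, independently of the run and of $(\mathcal B',\Gamma')$. So Event 2 has probability $o(1)$.

**Event 3: a cell spread over many ports.** Condition the ideal experiment on the run, on $\tau$, and on the depth-$(a+1)$ frame of the test. Let $\nu_\tau$ be the resulting distribution of $(b,\sigma,x,x',t)$, where $b$ is the setting of $\tau$. Under $\nu_\tau$, the setting $b$ is uniform, and given $b$, each of $x$ and $x'$ is uniform among the terminals of $\tau$.

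Let $O(b,\sigma,c)$ be the set of ports $y$ of $\tau$ with
$$\nu_\tau\big(y\text{ is the port of }x\text{ or of }x'\ \big|\ b,\ \sigma,\ f_t(x,x')=c\big)\ge\delta^2/16.$$
The set is empty if the condition has probability zero. It has at most $32/\delta^2$ elements, and it depends on the run only through $F$ and $\Phi$.

Event 3 says that $c$ is not crowded at $t$ and that neither port of the test lies in $O(b,\sigma,c)$.

**Lemma 5.5.** *In the ideal experiment, Event 3 has probability at most $\delta$.*

We prove this in Section 6.

**The owners.** By Lemma 5.3, in the real experiment one of the three events occurs with probability at most $2^{-a}+\delta+o(1)\le2\delta$.

Order the members of $\mathcal B'$ consistently with the order of their parents. For an address $c$, let $\sigma_c$ be the first member that claims $c$, and let $b$ be the actual setting of its parent. Define $\operatorname{Own}(c)$ to be the set of terminals of the ports in $O(b,\sigma_c,c)$. If no member claims $c$, the set is empty.

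Suppose that $c\notin P'$ and that none of the three events occurs. Then $c$ is neither $e$-heavy nor $e$-medium at $t$, so $\sigma$ claims it. Since Event 2 fails, $\sigma=\sigma_c$. Since $c$ is not crowded and Event 3 fails, $x$ or $x'$ lies in $\operatorname{Own}(c)$. This proves Lemma 5.4. ∎

### 5.3 The induction

**Lemma 5.6.** *Let $0\le k\le q$ and $a\ge a_0$, and suppose that $A_{2(q-k)+2}(a)\le L$. For every depth-$a$ publication $P$, there is a depth $j$ with $a\le j<A_{2(q-k)+2}(a)$ such that*
$$\Pr[\text{a depth-}j\text{ test is open and not }k\text{-stale for }P]\ \ge\ \tfrac1{10}-3\delta(q-k).$$

*Proof.* We use downward induction on $k$.

**The case $k=q$.** Take $j=a$ and consider the ideal experiment. If $t$ lies at relative position $u\in[0,1)$ in $I(\tau)$, then a given child is born by time $t$ with probability at most $u+1/X_a$. The test is therefore open with probability at least
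$$\int_0^{1/2}(1-2u)\,du-2/X_a=\tfrac14-o(1).$$

With probability $1-o(1)$, the two terminals lie in different children. In that case, whether their colors agree is a fair coin, independent of openness and of the simulation. By Lemmas 4.1 and 5.3, a real test is open and wrongly answered by the simulation with probability at least $1/8-o(1)$.

On $q$-stale tests the simulation agrees with the reader, which errs with probability at most $1/50$. The claim follows because $1/8-1/50>1/10$.

**The case $k<q$.** Put $h=2(q-k)$ and $R=2^{a^4}$. Define $a_1=a+1$ and $a_{r+1}=A_h(a_r)$. Since $a+1\le R\le A_{h+1}(a)$, we have
$$a_{R+1}\le A_{h+1}(R)\le A_{h+2}(a)\le L.$$

Let $P'$ be given by Lemma 5.4, and let $P_r$ be the depth-$a_r$ publication inherited from $P'$. For each $r\in[R]$, the induction hypothesis gives a depth $j_r\in[a_r,a_{r+1})$. A test of that depth is open and not $(k+1)$-stale for $P_r$ with probability at least $1/10-3\delta(q-k-1)$.

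Choose $r\in[R]$ uniformly, and take the owners from Lemma 5.4 for the distribution of $j_r$. It suffices to prove that
$$\Pr[\text{open, }k\text{-stale for }P\text{, and not }(k+1)\text{-stale for }P_r]\le3\delta. \tag{1}$$
Indeed, some $j_r$ then satisfies the lemma.

A test that is $k$-stale for $P$ is also $k$-stale for $P_r$. So in the event (1), the reader's $(k+1)$st address is $c=f_t(x,x')$, it lies outside $P'$, and it is written during $[s(\tau_{a_r}),t]$. Except on an event of probability $2\delta$, one of $x,x'$ also lies in $\operatorname{Own}(c)$.

For each depth-$(a+1)$ frame, let every write to an address $c$ during the lifetime of its batch put a *mark*, at the time of the write, on each terminal of $\operatorname{Own}(c)$. Suppose the event (1) occurs and $x\in\operatorname{Own}(c)$. As the test is open, its frame gives $x$ a mark during
$$J_r(x)=\big[\,s(\tau_{a_r}(x)),\ s(\tau_{j_r+1}(x))\,\big).$$

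For fixed $x$, the intervals $J_1(x),\dots,J_R(x)$ are disjoint. Moreover, for every $r$, the terminal $x$ is uniform and the grid is uniform for its batch. Each write falls in the lifetimes of at most $2^{a^2}$ depth-$(a+1)$ batches. Hence the expected total number of marks on $x$ is at most $2^{a^2}C\cdot32H_a/\delta^2$.

The same argument applies to $x'$. The probability in (1) is therefore at most
$$2\delta+\frac{64\cdot2^{a^2}CH_a}{\delta^2R}\le3\delta,$$
where we used $H_a=2^{O(a^3)}$, $R=2^{a^4}$, and $a\ge a_0$. ∎

*Proof of Theorem 5.2.* Every test is 0-stale, while $1/10-3\delta q>0$. So Lemma 5.6 cannot apply with $k=0$, $a=a_0$, and the empty publication. It follows that $L<A_{2q+2}(a_0)$.

Now $n\le A_2(L)$ and $a_0\le A_{q+O(1)}(C)$. Composing these three bounds gives $n\le A_{2q+O(1)}(C)$. ∎

## 6 Seeing Through a Network

In this section we prove Lemma 5.5. If Event 3 were likely, then a small sample of the memory would predict many sets of routes that end in the same group. This is impossible for random matchings.

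The depth-$(a+1)$ frame of an ideal test is independent of the run, and its distribution depends only on the batch of $\tau$. We may therefore draw one such frame for each depth-$a$ batch in advance, and use it for all blocks in that batch. This fixes $\Gamma$, $\Gamma'$, and $\nu_\tau$ for every depth-$a$ block $\tau$.

A *question* for $\tau$ is a triple $\xi=(x,x',t)$ of two terminals of $\tau$ and a time in $\Gamma'$. Write $f(\xi)=f_t(x,x')$.

Call an outcome $(b,\sigma,\xi)$ *bad* if Event 3 occurs and $x,x'$ have different ports in $\tau$. They have the same port with probability at most $H/M_L=o(1)$. Call the block $\tau$ *bad* if $\nu_\tau(\text{bad})\ge\delta/2$. It suffices to show that the expected fraction of bad blocks is at most $\delta/4+o(1)$.

### 6.1 A sample of the memory

Sample every address independently with probability $p=\gamma^5$. Call an address *popular* for $\tau$ if the simulation of a question drawn from $\nu_\tau$ reads it with probability at least $N^{-1/2}$. At most $q\sqrt N$ addresses are popular for $\tau$.

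The *record* $z$ consists of:

- all writes to sampled addresses, with their times and values;
- the advice of the chosen depth-$a$ frame of each batch;
- for each depth-$a$ block, its popular addresses and their contents in its snapshot.

Let $Y=n/M$ be the number of depth-$a$ blocks. The record has a prefix-free encoding with
$$\mathbb E|z|=O\big(w\,(pCn+Yq\sqrt N)\big). \tag{2}$$

Fix all randomness except the matchings of the depth-$a$ networks. In particular, we fix the sampled addresses and the chosen frames. This also fixes the terminals of every depth-$a$ port.

A question is *resolved* if every address read by its simulation is published, sampled, or popular. The record alone determines which questions are resolved, and their values $f(\xi)$.

A *candidate* for $\tau$ is a triple $(b,\xi,\tilde\xi)$ of a setting and two resolved questions such that:

- $f(\xi)=f(\tilde\xi)$;
- the four terminals have distinct ports;
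- at most $M^2/X$ resolved questions have the same time and the same value of $f$ as $\tilde\xi$.

The candidates are determined by $z$, and their number is at most
$$\Lambda=B^a\cdot M^2T'\cdot T'M^2/X.$$
The four ports and the setting $b$ specify four routes. The candidate is a *hit* if these routes end in the same group.

Scan the candidates in a fixed order, maintaining an initially empty edge set $U$. *Accept* a candidate if it is a hit and none of its four routes is contained in $U$. On acceptance, add the four routes to $U$. Then add in full every matching that has at least $N/4$ edges in $U$. If $N$ candidates are accepted, stop and call $\tau$ *rich*.

### 6.2 Few blocks are rich

**Lemma 6.1.** *The expected fraction of rich blocks is at most $\delta/4+o(1)$.*

*Proof.* First let $z$ be any fixed string, and let the matchings be uniformly random. Fix an increasing list of $N$ candidates for $\tau$. We bound the probability that these are the accepted ones, exposing edges as they enter $U$.

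Consider the next candidate on the list. Expose its first route, which ends in some group of $N/d$ vertices. Then expose the other three routes one at a time. The routes are vertex-disjoint, so for acceptance each of them must use an edge that is still unexposed.

Suppose that the last such edge of a route is in stage $\ell$. Given the earlier edges of the route, its head is uniform among at least $N/2$ vertices, since fewer than $N/4+3$ edges of its matching are exposed. The head must be a vertex from which exposed edges of the setting lead into the required group. There are at most $N/d$ such vertices.

Summing over $\ell$, each of the three routes succeeds with probability at most $2a/d$. Therefore
$$\Pr[\tau\text{ is rich}]\le\binom{\Lambda}{N}\Big(\frac{2a}{d}\Big)^{3N}\le\Big(\frac{24a^3B^aH\,T'^2M'^3}{X}\Big)^N\le M'^{-N},$$
where we used $d=M/M'$ and $N=M/H$.

Let $\rho_z$ be the number of blocks that are rich for the fixed string $z$. Different blocks have independent networks, so $\mathbb E\big[2^{\rho_zN\log M'}\big]\le2^Y$. Now let $z^*$ be the actual record, which depends on the matchings. By Kraft's inequality,
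$$\mathbb E\big[2^{\rho_{z^*}N\log M'-|z^*|}\big]\le\sum_z2^{-|z|}\,2^Y\le2^Y.$$
Jensen's inequality gives $\mathbb E[\rho_{z^*}]\,N\log M'\le\mathbb E|z^*|+Y$.

Average over the randomness that we fixed. Using (2), $YN=n/H$, and $pH=16\cdot4^a\gamma$, we obtain
$$\frac{\mathbb E[\rho_{z^*}]}{Y}=O\Big(\frac{w}{\log M'}\Big)\Big(pCH+\frac q{\sqrt N}\Big)=O\big(C\,2^{a^2+2a-a^3}\big)+o(1).$$
This is at most $\delta/4+o(1)$, since $a\ge a_0$. ∎

### 6.3 Bad blocks are rich

**Lemma 6.2.** *Fix the run and the frames. If $\tau$ is bad and its network is expanding, then $\tau$ is rich with probability $1-o(1)$ over the sampled addresses.*

*Proof.* Draw $(b,\sigma,\xi)$ from $\nu_\tau$. Then draw $\tilde\xi$ independently from $\nu_\tau$ conditioned on the same $b$, the same $\sigma$, and the same value of $f$. Let $\pi$ be the distribution of the triple $(b,\xi,\tilde\xi)$. Both $(b,\xi)$ and $(b,\tilde\xi)$ have the marginal given by $\nu_\tau$. In particular, each of the four routes is uniformly distributed.

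Call the triple *useful* if both outcomes are bad and the four ports are distinct. By Cauchy–Schwarz, both outcomes are bad with probability at least $\delta^2/4$. If $\xi$ is bad, then neither of its ports is in $O(b,\sigma,f(\xi))$, so $\tilde\xi$ uses one of them with conditional probability less than $\delta^2/8$. Useful triples therefore have $\pi$-measure at least $\delta^2/8$.

A useful triple is a hit whenever both its questions are resolved. Let $W$ be the measure of the useful triples for which this happens. A triple needs at most $2q$ addresses to be sampled, so
$$\mathbb E W\ge p^{2q}\delta^2/8.$$

Two triples are resolved independently unless they read a common unpopular address. Two independent draws from $\pi$ do so with probability at most $4q/\sqrt N$. Hence $\operatorname{Var}W\le4q/\sqrt N$.

Since $p^{-4q}=2^{O(L^4)}$, Chebyshev's inequality shows that, with probability $1-o(1)$,
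$$W\ge\gamma^{10q}\delta^2/16>4\gamma^{a/3}. \tag{3}$$
The second inequality uses $a\ge40q$.

Suppose that $\tau$ is not rich. At the end of the scan, every hit has a route contained in $U$. In each stage, the accepted routes contribute at most $4N$ edges to $U$, and completing matchings multiplies this by at most four. So $U$ has at most $16N$ edges in each stage.

The network is expanding and each of the four routes is uniform. Hence the triples with a route in $U$ have measure at most $4\gamma^{a/3}$. This contradicts (3). ∎

By Lemma 3.1, a block is expanding with probability $1-o(1)$. Lemmas 6.1 and 6.2 thus bound the expected fraction of bad blocks by $\delta/4+o(1)$. Event 3 has probability at most $\delta/2+\delta/4+o(1)\le\delta$, which proves Lemma 5.5. ∎

## 7 Lower Bounds for Decremental Connectivity

We now turn data structures into schemes. By running a constant number of independent copies and taking the majority, we may assume that each answer is wrong with probability at most $1/100$.

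For a given number of vertices, we use the largest instance that fits and pad it with isolated vertices. The numbers of vertices and terminals then differ by a constant factor, which is absorbed by moving up one row of Ackermann's function.

*Proof of Theorem 1.2.* Suppose that preprocessing and deletions always write at most $Cn$ cells in expectation, where $C\ge2$ is an integer. Let them be the writer.

The reader executes the query algorithm and keeps any writes to itself. It gives up after $100q$ probes, and makes dummy reads if it finishes earlier. By Markov's inequality, giving up adds at most $1/100$ to the error.

This is an $(O(C),O(q))$-scheme. Theorem 5.2 gives $n\le A_{O(q)}(C)$, that is, $C\ge\lambda_{O(q)}(n)$. ∎

*Proof of Theorem 1.1.* Suppose that every instance with at most $Q$ queries has expected cost at most $\eta Q$, where $\eta\ge1$. We insert expensive queries whenever they exist, as in the amortized argument of [FS89].

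After the deletions of each time step, repeat the following while fewer than $Q$ queries have been issued. If some query on two terminals would have expected cost more than $2\eta$, issue the first such query.

The expectation here is over the coins only, for the given graph and the operations so far. Thus each instance yields a fixed operation sequence, and the inserted queries do not depend on future deletions.

The sequence has fewer than $Q$ queries, since otherwise its expected cost would exceed $2\eta Q$. So at the end of every time step, every query on two terminals has expected cost at most $2\eta$.

Let the writer perform all writes of this sequence, including those of the inserted queries. Define the reader as in the previous proof. This is a $(C,q)$-scheme with $C=O(\eta Q/n)$ and $q=O(\eta)$. Theorem 5.2 gives
$$n\le A_{O(\eta)}(C)\le A_{O(\eta)}(\lceil Q/n\rceil+1).$$
Hence $\alpha(Q,n)=O(\eta)$. ∎

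*Proof of Corollary 1.3.* We may assume $m\le n\log n$. Put the hard instance on at most half of the vertices, and add edges among the others until there are $m$ in total. Theorem 1.2 gives $m=\Omega(n\lambda_k(n))$ for some constant $k$. ∎

*Proof of Corollary 1.4.* Replace each edge by $k$ parallel copies, and each deletion by $k$ deletions. Whenever a query is asked, the $k$-edge-connected components and classes are exactly the connected components of the original graph. ∎

## 8 Omitted Proofs

*Proof of Lemma 3.1.* We first show that, with probability $1-O(1/N)$, a given stage has the following sparsity property: every set of $v\le2\gamma^2N$ vertices spans at most $h=\gamma Bv/2$ edges.

Direct the edges of the stage forward, and fix such a set. At most $Bv$ edges have their tail in it. Any $h$ given ones all have their head in it with probability at most $(v/N)^h$. So the set violates the property with probability at most
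$$\binom{Bv}{h}\Big(\frac vN\Big)^h\le\Big(\frac{6v}{\gamma N}\Big)^h\le\Big(\frac vN\Big)^{h/4}\le\Big(\frac vN\Big)^{3v}.$$
There are at most $(6N/v)^v$ sets of size $v$. The total failure probability is thus at most $\sum_{1\le v\le 2\gamma^2N}(v/N)^v=O(1/N)$.

Assume that all stages are sparse in this sense. Let $U$ have at most $16N=\gamma^4BN$ edges in each stage, and consider one stage. At most $2\gamma^2N$ vertices have more than $\gamma^2B$ incident edges of $U$ in it. Call these vertices *large*.

We assign each edge of $U$ in this stage to one of its endpoints. If it has an endpoint that is not large, choose that one. By sparsity, every nonempty set of large vertices contains a vertex with at most $\gamma B$ edges inside the set. Repeatedly remove such a vertex and assign those edges to it. In the end, every vertex has received at most $\gamma B$ edges.

Let $S_\ell$ be the $N\times N$ matrix that counts the edges of $U$ in stage $\ell$, divided by $B$. The assignment writes $S_\ell$ as a sum of two nonnegative matrices. One has row sums at most $\gamma$ and column sums at most 1, and for the other the roles are reversed.

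The spectral norm of a nonnegative matrix is at most the geometric mean of its largest row sum and its largest column sum. So $\|S_\ell\|\le2\sqrt\gamma\le\gamma^{1/3}$. The fraction of routes contained in $U$ is
$$N^{-1}\mathbf 1^{\mathsf T}S_1\cdots S_D\mathbf 1\le\gamma^{D/3}.\qquad∎$$

*Proof of Lemma 4.1.* Let $\tau$ be the block. It and all its ancestors have been born, so their hubs are isolated and their networks consist of disjoint routes. The routes leading into any port of a child of $\tau$ therefore form a tree, attached to the rest of the graph only at that port.

For a child $\sigma$, take these trees together with $\sigma$ and all its descendants. If $\sigma$ has been born, no edge leaves this subgraph. Otherwise, exactly one edge leaves it, joining the hub of $\sigma$ to its color, and all terminals of $\sigma$ are connected to that hub.

The poles of $\tau$ have no other edges. Hence they are in different components, and every terminal of an unborn child is connected to that child's color. ∎

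*Proof of Lemma 5.3.* Batch sizes are not random. So step 2 chooses a frame with probabilities independent of the run, and then a uniform member of its batch.

Fix the frame and condition on $F$. The variables $Z_\tau$ are independent, so the chain rule gives
$$\sum_{\tau\in\mathcal B}I(Z_\tau;\Phi,Z_{<\tau})=\sum_{\tau\in\mathcal B}I(Z_\tau;\Phi\mid Z_{<\tau})=I\big((Z_\tau)_{\tau\in\mathcal B};\Phi\big)\le\frac{3|\mathcal B|}{w}.$$

By Pinsker's inequality and concavity, replacing $Z_\tau$ by an independent copy changes the law of $(\tau,\Phi,Z_{<\tau},Z_\tau)$ by at most $\sqrt{3/w}$ in total variation. Step 3 applies the same random procedure in both experiments, which cannot increase this distance. ∎
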